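\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\calS}{\mathcal S}
\newcommand{\calB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\arcsinh}{arcsinh}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\fil}{fill}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Few filling systoles and critical points of small index in every genus}
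\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every large genus $g$, we construct a closed hyperbolic surface whose systoles fill and number at most $(\kappa+o(1))g/\log g$, where $\kappa=8\log(1+\sqrt2)\approx7.05$. It is a critical point of the systole function. Conversely, the length differentials of any filling set of systoles span a space of dimension at least $(\kappa/2-o(1))g/\log g$. Hence the least size of a filling set of systoles, the least index of a critical point and the codimension of Thurston's spine all have order $g/\log g$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T_g$ be the Teichm\"uller space of closed oriented hyperbolic surfaces of genus $g\geq2$. The \emph{systoles} of $X\in\T_g$ are its shortest closed geodesics, and $\sys(X)$ is their length. A set of geodesics \emph{fills} if it cuts the surface into disks. Two approaches to the topology of moduli space are based on these notions. Thurston \cite{Thurston} proposed as a spine the set $\X_g\subset\T_g$ of surfaces whose systoles fill. Schmutz Schaller \cite{Schmutz} proposed to do Morse theory with $\sys$, which Akrout \cite{Akrout} showed to be a topological Morse function on $\T_g$.

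Three numbers measure how economical these constructions are: the least cardinality $\fil(g)$ of a filling set of systoles on a surface of genus $g$, the codimension of $\X_g$, and the least index $\ind(g)$ of a critical point of $\sys$. Throughout the paper,
\[
\lambda=2\arcsinh1=2\log(1+\sqrt2)\qquad\text{and}\qquad\kappa=4\lambda=7.0509\ldots
\]

Anderson, Parlier and Pettet \cite{APP} proved $\fil(g)\geq(\pi-o(1))g/\log g$, and Gao, Wang and Wang \cite{GWW} raised the constant to $\kappa/2$. Much less was known about lower bounds for the other two numbers, because length functions can have linearly dependent differentials. The best result we know is Chen's bound of order $\log\log g$ for $\ind(g)$ \cite{Chen}.

In the other direction, Fortier Bourque \cite{FB} showed that $\fil(g)$ and $\ind(g)$ are $o(g)$ along a sequence of genera. He conjectured the same for $\codim\X_g$, and made progress on this in \cite{FBdim}. Irmer and Mathieu \cite{IM} obtained $\fil(g)=o(g/\sqrt{\log g})$ along a sequence, and Mathieu \cite{MathieuDim} proved the conjecture with that rate. Recently, Mathieu \cite{Mathieu} used congruence covers to show that
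\[
\fil(g)<9\log(2+\sqrt3)\,\frac g{\log g}=11.85\ldots\frac g{\log g}
\]
for infinitely many $g$. As he points out, the best bound known in all genera remained $\fil(g)\leq2g$. Our main result gives the order of growth of all three numbers, with no restriction on the genus and with a smaller constant.

\begin{thm}\label{thm:main}
As $g\to\infty$ through all integers, each of $\fil(g)$, $\codim\X_g$ and $\ind(g)$ lies between
\[
\Bigl(\frac\kappa2-o(1)\Bigr)\frac g{\log g}\qquad\text{and}\qquad\bigl(\kappa+o(1)\bigr)\frac g{\log g}.
\]
\end{thm}

The upper bounds come from the following construction, in which the systole can be prescribed as well as the genus.

\begin{thm}\label{thm:construction}
Let $0<\eps<1/2$. There is a $p_0$ such that for every sufficiently large $g$ and every integer $p\geq p_0$ with $p\lambda\leq(1-\eps)\log g$, some $X\in\T_g$ has the following properties.
\begin{enumerate}[\upshape(i)]
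\item It has exactly $n=(4+o(1))g/p$ systoles. They fill and have length $p\lambda+o(1)$.
\item It is a critical point of $\sys$ of index $n-1$.
\item It lies on a smooth submanifold of $\T_g$ of codimension $n-1$ which is contained in $\X_g$.
\end{enumerate}
The error terms tend to $0$ as $g\to\infty$, uniformly in $p$.
\end{thm}

For the lower bounds, let $\ell_\alpha:\T_g\to\R$ be the length function of a curve $\alpha$. The \emph{rank} of a set of closed geodesics on $X$ is the dimension of the span of their differentials $d\ell_\alpha$ at $X$.

\begin{thm}\label{thm:rank}
If $X\in\T_g$ has $\sys(X)=\ell\geq500$, then the rank $r$ of any filling set of systoles on $X$ satisfies
\[
r\,\ell\geq\frac{\kappa\,(g-1)}{1+\kappa/\log\ell}.
\]
\end{thm}

The surfaces of Theorem~\ref{thm:construction} have $r\ell=(\kappa+o(1))g$. Thus Theorem~\ref{thm:rank} is asymptotically sharp whenever $\ell\to\infty$ with $\ell\leq(1-\eps)\log g$. We do not close the factor $2$ in Theorem~\ref{thm:main}. It is the ratio between the area bound $\sys\leq2\log(4g-2)$ and the largest systole that we can reach. By Theorem~\ref{thm:rank}, lowering the upper constant would require surfaces with systole at least $(1+\delta)\log g$, for a fixed $\delta>0$, in every large genus. The best result in every genus that we know of is Cai's $\log g-12\log\log g$ \cite{Cai}.

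\subsection*{Organization}
In Section~\ref{sec:curves} we make $n$ circles cross one another, $p$ times each, without creating short loops. The method is the switching argument of Erd\H os and Sachs \cite{ES}, with length measured by products of matrices as in the work of Petri and Walker \cite{PW}. In Section~\ref{sec:faces} we arrange that the resulting surface has genus exactly $g$. It has no symmetry in general, so the metric has to be found by solving equations. We do this in Section~\ref{sec:gluing}, using parallelograms in Minkowski space. The systoles are identified in Section~\ref{sec:systoles} and the index is computed in Section~\ref{sec:critical}. Section~\ref{sec:lower} contains the lower bounds and the proof of Theorem~\ref{thm:main}.

\section{Curve systems}\label{sec:curves}

Until the end of Section~\ref{sec:critical}, we fix $\eps$ and take $g$ and $p\geq1000$ as in Theorem~\ref{thm:construction}, with $g$ large in terms of $\eps$. Implied constants do not depend on $g$ or $p$. Set
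\[
t=\log g,\qquad W=g^{1/2-\eps/4}.
\]
Note that $p\leq t$. Choose a multiple $N$ of $p$ such that
\begin{equation}\label{eq:N}
t^{301}\leq N-(2g-2)\leq t^{301}+p,
\end{equation}
and let $n=2N/p$.

\subsection*{Configurations}
Take $n$ disjoint cycles with $p$ edges each. We call them \emph{curves}, and we call their $2N$ vertices \emph{slots}. A \emph{crossing} is a pair of slots, together with one of the two cyclic orders on their four half-edges in which the half-edges of each slot are opposite. A \emph{configuration} is a set of $N$ crossings that uses every slot once. Identifying the two slots of each crossing turns it into a $4$-valent ribbon graph. The set of edges does not depend on the configuration.

All paths are nonempty and without backtracking. At each interior vertex a path turns left, goes straight or turns right, so a path with $k$ edges has a \emph{word} of $k-1$ letters $L,S,R$. A \emph{loop} is a path that starts and ends at the same crossing, called its base. It is \emph{simple} if there is no other repetition among the crossings it visits.

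\subsection*{Words}
We identify a word with the corresponding product of the matrices
\[
L=\begin{pmatrix}1&\sqrt2\\0&1\end{pmatrix},\qquad
S=\begin{pmatrix}\sqrt2&1\\1&\sqrt2\end{pmatrix},\qquad
R=\begin{pmatrix}1&0\\\sqrt2&1\end{pmatrix},
\]
and write $\|w\|$ for the sum of the entries of $w$. Each letter dominates the identity entrywise, so deleting letters from a word does not increase any entry. Reversing a path transposes its word. The entries of $S^k$ are $\cosh(k\lambda/2)$ and $\sinh(k\lambda/2)$. We also note that
\begin{equation}\label{eq:rows}
\text{if $w$ begins with $R$ or $S$, then $w_{1j}\leq\sqrt2\,w_{2j}$ for $j=1,2$.}
\end{equation}

\begin{lem}\label{lem:words}
There are $O(W^2\log^2W)$ pairs of words $(w_1,w_2)$ such that $\|w_1w_2\|<W$.
\end{lem}
\begin{proof}
The three letters send the open positive quadrant into disjoint sectors and increase the sum of the coordinates. Hence $w$ is determined by the vector $w\,(1,\sqrt2)^\intercal$. This vector lies in $\Z\times\sqrt2\Z$ or in $\sqrt2\Z\times\Z$, so there are $O(V^2)$ words with $\|w\|\leq V$. By dyadic decomposition, there are $O(V^2\log2V)$ pairs of words with $\|w'\|\|w''\|\leq V$.

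It now suffices to count words $w$ with $\|w\|<W$ and one marked letter. If that letter is $S$, write $w=w'Sw''$, so that $\|w'\|\|w''\|\leq\|w\|$. If it is $L$, write $w=w'L^kw''$, where $L^k$ is the maximal run containing it. By \eqref{eq:rows} and its analogue for columns, the second row of $w''$ sums to at least $\|w''\|/3$ and the first column of $w'$ to at least $\|w'\|/3$. Thus $k\|w'\|\|w''\|\leq9\|w\|$. The letter $R$ is symmetric, and the total count is $O\bigl(\sum_{k\leq9W}k(W/k)^2\log W\bigr)$.
\end{proof}

A path is \emph{short} if its word $w$ satisfies $\|w\|<W$ and does not contain $p-1$ consecutive letters $S$. A configuration is \emph{good} if it has no short loop. Subpaths of short paths are short, so it is enough to exclude short simple loops.

Two crossings are \emph{near} if they are equal or are joined by a path with word $w_2\tau w_1$, where $\tau$ is a letter or is empty and $\|w_1w_2\|<W$. Otherwise they are \emph{far}. This relation is symmetric, and the ends of a short path are near. A path is determined by its first half-edge and its word. By Lemma~\ref{lem:words}, in any configuration, each crossing is therefore near at most
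\begin{equation}\label{eq:M}
M=Ng^{-\eps/3}
\end{equation}
crossings.

\subsection*{Switches}
Let $T$ be a set of pairwise far crossings in a configuration $\omega$. A \emph{switch} along $T$ replaces $T$ by any other set of crossings on the same slots, in such a way that no two slots that were paired in $T$ remain paired.

\begin{lem}\label{lem:switch}
Let $\omega'$ be obtained from $\omega$ by a switch. Every short simple loop of $\omega'$ either is a short simple loop of $\omega$ or has more edges than one of those. In particular, if $\omega$ is good then so is $\omega'$.
\end{lem}
\begin{proof}
Let $\gamma$ be a short simple loop of $\omega'$, with word $w$. If it visits no new crossing, it is a loop of $\omega$ with the same word.

Suppose that it visits exactly one new crossing $z$. If it uses only one slot of $z$, then again it is a simple loop of $\omega$ with the same word. Otherwise, reading $\gamma$ cyclically from $z$ gives a path in $\omega$ between two distinct crossings of $T$. The word of this path is $w$ if $z$ is the base. If not, it has the form $w_2\tau'w_1$ where $w=w_1\tau w_2$. In both cases we contradict the assumption that the crossings of $T$ are far.

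Finally, if $\gamma$ visits at least two new crossings, they cut it into at least two arcs. One of these does not have the base in its interior. That arc is a short path in $\omega$ with both ends in $T$. Its ends are thus at the same crossing of $\omega$, and it is a short simple loop with fewer edges than $\gamma$.
\end{proof}

\begin{lem}\label{lem:exists}
Good configurations exist.
\end{lem}
\begin{proof}
Suppose not. Choose $\omega$ so that the least number $k$ of edges in a short simple loop is as large as possible, and then so that there are as few such loops with $k$ edges as possible. Let $\gamma$ be one of them. It uses both slots of some crossing $x$, for otherwise it would be a whole curve and have word $S^{p-1}$. Since $M<N$, some crossing $y$ is far from $x$. A switch along $\{x,y\}$ destroys $\gamma$. By Lemma~\ref{lem:switch}, it creates no short simple loop with at most $k$ edges. This contradicts the choice of $\omega$.
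\end{proof}

\section{Faces}\label{sec:faces}

A \emph{face} of a configuration is a boundary component of the ribbon graph, that is, a closed path that always turns left. Each of its turns is a \emph{corner}, and the number $m_f$ of corners of a face $f$ is its \emph{length}. There are four corners at each crossing. In a good configuration we have $2m_f\geq\|L^{m_f-1}\|\geq W$, so
\begin{equation}\label{eq:longfaces}
m_f\geq W/2.
\end{equation}
The \emph{intersection graph} has a vertex for each curve and an edge for each crossing. If it is connected and there are $F$ faces, then capping the faces with disks gives a closed oriented surface of Euler characteristic $F-N$. The goal of this section is to make this equal to $2-2g$.

\begin{prop}\label{prop:config}
There is a good configuration with exactly $N-(2g-2)$ faces whose intersection graph is connected and has diameter at most $t^{302}$.
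\end{prop}

We first find a good configuration with too few faces, and then split some of them.

\subsection*{Random configurations}
Let $m_0=\lfloor N/t^{300}\rfloor$. A set of curves \emph{spans} the crossings whose two slots lie on it. A configuration is \emph{sparse} if every set of $s\leq2m_0$ curves spans at most $1.01s$ crossings. A corner of a face is \emph{isolated} if the face has no other corner at the same crossing. The next proof uses switches to estimate probabilities, as in \cite{MWW}.

\begin{lem}\label{lem:random}
There is a sparse good configuration in which $\sum_{m\leq m_0}I_m/m=O(t)$, where $I_m$ is the number of isolated corners on faces of length $m$.
\end{lem}
\begin{proof}
Let $\omega$ be uniformly distributed among the good configurations. We claim that for any set $P$ of $k\leq N/2$ possible crossings,
\begin{equation}\label{eq:spread}
\Pr(P\subset\omega)\leq(8/N)^k.
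\end{equation}
Fix $x\in P$. If $P\subset\omega$, at least $N/4$ crossings $y\in\omega\setminus P$ are far from $x$. For each of them, perform one switch along $\{x,y\}$. The result $\omega'$ is good and contains $P\setminus\{x\}$. The slots of $y$ are the partners in $\omega'$ of the slots of $x$, so each $\omega'$ arises from at most two pairs $(\omega,y)$. Hence $\Pr(P\subset\omega)\leq(8/N)\Pr(P\setminus\{x\}\subset\omega)$, and \eqref{eq:spread} follows by induction.

A set of $s$ curves carries at most $(ps)^2$ possible crossings. For $s\leq2m_0$ and $k=\lfloor1.01s\rfloor+1$, the probability that some set of $s$ curves spans $k$ crossings is therefore at most
\[
\binom ns\binom{(ps)^2}k\Bigl(\frac8N\Bigr)^k
\leq\Bigl(\frac{eN}s\Bigr)^s\Bigl(\frac{8et^2s}N\Bigr)^{1.01s}
\leq\bigl(O(t^{2.02-3})\bigr)^s.
\]
Summing over $s$ shows that $\omega$ is sparse with probability $1-o(1)$.

Now fix an oriented edge $d$ and $m\leq m_0$. Suppose that the face which starts along $d$ has length $m$, and that its corner at the initial crossing $x$ of $d$ is isolated. Switch along $\{x,y\}$, where $y$ is one of at least $N/4$ crossings that are far from $x$ and not on this face. In the new configuration, the left-turning path with $m$ edges that starts along $d$ is unchanged. Its two ends are the two slots of $x$, and their partners are the slots of $y$. So each result arises from at most four pairs $(\omega,y)$, and the event under consideration has probability at most $16/N$. There are $4N$ oriented edges, so $I_m$ has expectation at most $64$. Markov's inequality finishes the proof.
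\end{proof}

Let $\omega_0$ be the configuration given by Lemma~\ref{lem:random}. We partition its corners into \emph{blocks}, each of which is a sequence of consecutive corners along a face. A face of length at most $m_0$ forms a single block. Longer faces are cut into blocks of size between $m_0/2$ and $m_0$.

\begin{lem}\label{lem:blocks}
There are $O(t^{300})$ blocks, and at least $4N/5$ crossings have their four corners in four distinct blocks.
\end{lem}
\begin{proof}
Consider a block of size $m$. By \eqref{eq:longfaces}, we have $m\geq2000$. Say it meets $j\leq m$ crossings, of which $j_1$ are met only once. Let $H$ be the set of edges that join consecutive corners of the block. Two different corners at one crossing involve at least three half-edges, so $2|H|\geq3j-j_1-2$.

The $2j$ slots of these crossings and the edges in $H$ form a subgraph of a disjoint union of $p$-cycles. This subgraph has at most $2j-|H|+2j/p$ components, so the slots lie on at most that many curves. By sparsity,
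\[
j\leq1.01\Bigl(\frac{j+j_1}2+1+\frac{2j}p\Bigr).
\]
Since $p\geq1000$, this gives $j-j_1\leq0.024j+2\leq m/40$. Hence at most $m/10$ corners of the block share their crossing with another corner of the block.

Summing over the blocks, there are at most $4N/10$ such corners, and they lie at no more than $N/5$ crossings. We also see that a face of length $m\leq m_0$ has at least $9m/10$ isolated corners. By Lemma~\ref{lem:random}, there are $O(t)$ such faces. The other blocks number $O(N/m_0)$.
\end{proof}

\subsection*{Adjusting the genus}

\begin{proof}[Proof of Proposition~\ref{prop:config}]
We first make the configuration connected. In the intersection graph of $\omega_0$, a set of $s$ vertices together with its neighbors spans at least $ps/2$ edges. By sparsity, balls therefore at least double in size at each step until they have more than $m_0$ vertices. So every ball of radius $2t$ has more than $m_0$ vertices, and at most $n/m_0=O(t^{300})$ such balls can be disjoint. It follows that there are $O(t^{300})$ components, and that they have spanning trees whose diameters add up to $O(t^{301})$.

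Crossings in different components are far. We can thus join two components by a switch along two crossings that are not in their spanning trees, and use one of the new crossings to join the trees. Repeating this $O(t^{300})$ times gives a good configuration $\omega_1$ whose intersection graph has a spanning tree of diameter at most $t^{302}$. It has $F_1=O(t^{300})$ faces. Delete from the blocks all corners at the crossings involved in these switches, and cut the blocks at those places. There are still $O(t^{300})$ blocks, and each is a sequence of consecutive corners in $\omega_1$.

Since $\omega_1$ is connected, $N-F_1$ is even. By \eqref{eq:N}, the number $F_2=N-(2g-2)-F_1$ of missing faces is even and lies between $4$ and $2t^{301}$.

At each crossing $x$, label the half-edges $x_1,\ldots,x_4$ cyclically, so that the $i$-th corner enters by $x_i$ and exits by $x_{i+1}$. At least $N/2$ crossings lie outside the spanning tree and have their corners in four distinct blocks. By \eqref{eq:M}, we can choose $g^{\eps/3}/2$ of them that are pairwise far. Apply the pigeonhole principle, and then the Erd\H os--Szekeres theorem on monotone subsequences three times. As $g^{\eps/3}$ exceeds every fixed power of $t$, we get a sequence of $F_2$ pairwise far crossings outside the tree and four distinct blocks $B_1,\ldots,B_4$ with the following property: for each $i$, the $i$-th corners of the sequence lie in $B_i$, in increasing or in decreasing order.

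To \emph{exchange} two crossings $x$ and $y$ is to replace them by the crossings with cyclic orders $(x_1,y_2,x_3,y_4)$ and $(y_1,x_2,y_3,x_4)$. For each $i$, this swaps the exits of their $i$-th corners. Swapping the exits of two corners splits a face if the corners are on the same face, and merges two faces otherwise. We use two moves.

\emph{Adding four faces.} Exchange two consecutive terms of the sequence. In each $B_i$, the portion between their corners closes up into a new face.

\emph{Adding six faces.} Let $x,y,y',z$ be consecutive terms. Exchanging $x$ and $z$ cuts off four new faces $f_1,\ldots,f_4$, where $f_i$ contains the $i$-th corners of $y$ and $y'$. Exchanging $y$ and $y'$ then splits each $f_i$ in two. The crossing $(y_1,y'_2,y_3,y'_4)$ now has its corners on four distinct faces. Reverse its cyclic order. This swaps the exits of both pairs of opposite corners, and so removes two faces. The net gain is six.

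Moves performed on disjoint groups of consecutive terms affect disjoint portions of the blocks, so their effects add up. Since $F_2$ is a sum of fours and sixes, we can add exactly $F_2$ faces. Taken together, the moves form a single switch of $\omega_1$ that does not touch the spanning tree. The result is good by Lemma~\ref{lem:switch}.
\end{proof}

\section{Gluing}\label{sec:gluing}

Fix a configuration as in Proposition~\ref{prop:config}, and set $D=t^{302}$ and $\mu=g^{-1/4}$. By \eqref{eq:N} and \eqref{eq:longfaces},
\begin{equation}\label{eq:mu}
\sum_f1/m_f\leq\mu.
\end{equation}
We build a hyperbolic surface out of one quadrilateral for each crossing. Each quadrilateral is the radial projection of a parallelogram in Minkowski space $\R^{2,1}$ to the hyperboloid $\HH$. This description is in the spirit of Penner's decorated surfaces \cite{Penner} and of Fuchsian polyhedra \cite{Fillastre}. Its advantage is that criticality will come for free.

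\subsection*{Quadrilaterals}
Let $u,u'$ and $\rho=(\rho_{ij})_{i,j=\pm1}$ be close to $0$. We look for a basis $A,B,Z$ of $\R^{2,1}$ with $\ip AA=e^{2u}$ and $\ip BB=e^{2u'}$ such that the vectors
\[
v_{ij}=Z+iA/2+jB/2
\]
satisfy $\ip{v_{ij}}{v_{ij}}=-\rho_{ij}$. These four equations are equivalent to
\begin{gather*}
\ip ZZ=-\tfrac14\Bigl(e^{2u}+e^{2u'}+\sum\rho_{ij}\Bigr),\qquad\ip AB=-\tfrac12\sum ij\rho_{ij},\\
\ip ZA=-\tfrac14\sum i\rho_{ij},\qquad\ip ZB=-\tfrac14\sum j\rho_{ij}.
\end{gather*}
The resulting Gram matrix is close to $\operatorname{diag}(1,1,-1/2)$. So the basis exists, is unique up to isometry, and can be chosen to depend smoothly on the parameters, with $Z$ future-pointing. When all $\rho_{ij}\geq0$, the rays through the $v_{ij}$ span a convex quadrilateral $Q(u,u',\rho)\subset\HH$. In particular, $Q(0,0,0)$ is the regular ideal square. We need three properties.

\emph{Sides.} The Gram matrix of $v_{1,j}$ and $v_{-1,j}$ depends only on $u$ and their two parameters $\rho$. Their difference is $A$, so the line $A^\perp$ meets the side between them orthogonally, at a point determined by the same data. The same holds for $B$ and the other two sides.

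\emph{Lengths.} The ends of the segment $A^\perp\cap Q$ are given by the projections of $Z\pm B/2$ to $A^\perp$. Its length is thus a smooth function $\phi(u,u',\rho)$ near the origin. For $\rho=0$, the two vectors are already in $A^\perp$ and give $\cosh\phi=1+2e^{2(u'-u)}$. Hence
\begin{equation}\label{eq:phi}
\phi(u,u',0)=2\arcsinh e^{u'-u}=\lambda+\sqrt2\,(u'-u)+q(u'-u),
\end{equation}
where $q$ is smooth and $q(0)=q'(0)=0$.

\emph{Angles.} Let $v$ be one of the four vectors, with parameter $r^2$, and let $v',v''$ be its neighbors. The angle $\theta$ at $v$ is small and satisfies
\[
\sin\theta=\frac{r\,|\det(v,v',v'')|}{\sqrt{\ip v{v'}^2-\ip vv\ip{v'}{v'}}\,\sqrt{\ip v{v''}^2-\ip vv\ip{v''}{v''}}}.
\]
At the origin, the determinant has absolute value $1/\sqrt2$ and $\ip v{v'}=\ip v{v''}=-1/2$. Therefore
\begin{equation}\label{eq:psi}
\theta=r\,\psi(u,u',\rho),\qquad\text{where $\psi$ is smooth and }\psi(0)=2\sqrt2.
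\end{equation}

\subsection*{Cone surfaces}
Choose a small number $u_\alpha$ for each curve $\alpha$ and a number $\sigma_f\in[2,3]$ for each face $f$, and set $r_f=\sigma_f/m_f$. At a crossing of curves $\alpha$ and $\beta$, index the corners by $(i,j)$, where $i$ records the side of $\alpha$ and $j$ the side of $\beta$. To this crossing we assign $Q(u_\alpha,u_\beta,\rho)$, where $\rho_{ij}=r_f^2$ if the corner $(i,j)$ lies on the face $f$. The sides of the quadrilateral correspond to the half-edges at the crossing.

By the first property, the two sides that correspond to an edge have the same length. Gluing them gives a hyperbolic cone surface of genus $g$ with one cone point for each face. By the same property, the segments $A^\perp\cap Q$ and $B^\perp\cap Q$ join up to form $n$ closed geodesics, one for each curve, which cut the surface into disks.

Let $\ell_\alpha(u,\sigma)$ be the length of the geodesic $\alpha$. Let $\psi_f(u,\sigma)$ be the average of the functions $\psi$ in \eqref{eq:psi} over the corners of $f$. The cone angle at $f$ is then $\sigma_f\psi_f$.

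\subsection*{Equal lengths}
Let $V\subset\R^n$ be the subspace of vectors with zero sum, and let $\Pi:\R^n\to V$ be the orthogonal projection.

\begin{prop}\label{prop:metric}
For $\eta\in V$ near $0$, there are parameters $u\in V$ and $\sigma$, depending smoothly on $\eta$, such that all cone angles equal $2\pi$ and $\Pi(\ell_\alpha)_\alpha=\eta$. They satisfy $\|u\|_\infty=o(1)$. For $\eta=0$, the common value of the $\ell_\alpha$ is $p\lambda+o(1)$.
\end{prop}
\begin{proof}
Let $\Delta$ be the Laplacian of the intersection graph, so that $(\Delta u)_\alpha=\sum_{\beta\sim\alpha}(u_\alpha-u_\beta)$. Equip $V$ with the norm given by $|u|^2=u\cdot\Delta u$, which is the sum of $(u_\alpha-u_\beta)^2$ over all crossings. Applying the Cauchy--Schwarz inequality along a path from the maximum of $u$ to its minimum gives $\|u\|_\infty\leq\sqrt D\,|u|$. For $z\in V$, we then have $|\Delta^{-1}z|^2=z\cdot\Delta^{-1}z\leq\sqrt D\,\|z\|_1|\Delta^{-1}z|$, that is,
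\begin{equation}\label{eq:green}
|\Delta^{-1}z|\leq\sqrt D\,\|z\|_1.
\end{equation}

We work on the compact convex set $K$ of pairs $(u,\sigma)$ with $u\in V$, $|u|\leq\sqrt\mu$ and all $\sigma_f\in[2,3]$. On this set, $\|u\|_\infty\leq\sqrt{D\mu}=o(1)$. Define $E=(E_\alpha)_\alpha$ by
\[
\ell_\alpha=p\lambda-\sqrt2\,(\Delta u)_\alpha+E_\alpha(u,\sigma).
\]
By \eqref{eq:phi}, each crossing on $\alpha$ contributes $q(u_\beta-u_\alpha)$ to $E_\alpha$, plus a smooth function that vanishes when $\rho=0$. By \eqref{eq:mu}, the sum of $r_f^2$ over all corners is $\sum_f\sigma_f^2/m_f\leq9\mu$. Hence
\begin{equation}\label{eq:E}
\|E\|_1=O(|u|^2+\mu)=O(\mu).
\end{equation}
In the same way, the derivatives in a direction $(\dot u,\dot\sigma)$ satisfy
\begin{align*}
\|\dot E\|_1&=O\bigl(|u||\dot u|+\mu\|\dot u\|_\infty+\mu\|\dot\sigma\|_\infty\bigr)=O\bigl(\sqrt\mu\,(|\dot u|+\|\dot\sigma\|_\infty)\bigr),\\
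|\dot\psi_f|&=O\bigl(\sqrt D\,|\dot u|+\mu\|\dot\sigma\|_\infty\bigr).
\end{align*}

The desired parameters are the fixed points of
\[
\Phi_\eta(u,\sigma)=\Bigl(\tfrac1{\sqrt2}\Delta^{-1}(\Pi E-\eta),\ (2\pi/\psi_f)_f\Bigr).
\]
Suppose that $\|\eta\|_1<\mu$. By \eqref{eq:green} and \eqref{eq:E}, the first component has norm $O(\sqrt D\mu)=o(\sqrt\mu)$. The entries of the second are $\pi/\sqrt2+o(1)$. So $\Phi_\eta$ maps $K$ into its interior. For the norm $|\dot u|+\|\dot\sigma\|_\infty/D$, the derivative of $\Phi_\eta$ has operator norm $O(D^{3/2}\sqrt\mu+D^{-1/2})=o(1)$. Thus $\Phi_\eta$ has a unique fixed point, which is smooth in $\eta$ by the implicit function theorem. Finally, the mean of the $\ell_\alpha$ is $p\lambda+O(\mu)$ by \eqref{eq:E}.
\end{proof}

We write $X_\eta\in\T_g$ for the resulting hyperbolic surface, and $X=X_0$.

\section{Systoles}\label{sec:systoles}

We compare $X$ with the cusped surface $Y$ obtained by using the ideal square $Q(0,0,0)$ at every crossing. Model this square on the one with vertices $0,1/\sqrt2,\sqrt2,\infty$ in the upper half-plane. The matrices $L,S,R$ send the side $(0,\infty)$ to the three other sides and respect their midpoints. Closed geodesics in $Y$ therefore correspond to closed paths without backtracking whose cyclic word $w$ is not a power of $L$ or of $R$, and $2\cosh(\text{length}/2)=\tr w$.

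\begin{lem}\label{lem:cusped}
Every closed geodesic in $Y$, other than the $n$ curves traversed once, has length at least $(1+\eps/2)p\lambda-O(1)$.
\end{lem}
\begin{proof}
Suppose first that the closed path runs along $p$ consecutive edges of one curve. Its remaining edges form a loop, say with word $w'$. This loop is not short, so $\|w'\|\geq\min(W,\|S^{p-1}\|)$. All entries of $S^{p-1}$ are comparable to $e^{p\lambda/2}$, and $e^{p\lambda/2}\leq W$. Hence $\tr w\geq\tr(S^{p-1}w')\geq ce^{p\lambda}$ for an absolute constant $c>0$.

Otherwise the path makes a turn, say to the left. As $w$ is not a power of $L$, we can rotate it into the form $w'L$ where $w'$ begins with $R$ or $S$. Then $w'$ is the word of a loop and does not contain $S^{p-1}$, so $\|w'\|\geq W$. By \eqref{eq:rows},
\[
\tr w=w'_{11}+w'_{22}+\sqrt2\,w'_{21}\geq\|w'\|/3\geq W/3.
\]
It remains to note that $2\log W=(1-\eps/2)t\geq(1+\eps/2)p\lambda$.
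\end{proof}

The following argument is a variant of Brooks's comparison between a surface with large cusps and its compactification \cite{Brooks}.

\begin{prop}\label{prop:systoles}
If $p\geq p_0(\eps)$ and $g$ is large, then the systoles of $X$ are exactly the $n$ curves.
\end{prop}
\begin{proof}
Fix a small $c>0$, and remove from each quadrilateral the four sectors $\{y:-\ip y{v_{ij}}<c\}$. In $Y$, the sectors form disjoint cusp neighborhoods. In $X$, they form disjoint disks, and the disk at $f$ has radius $T_f$ with $\cosh T_f=c/r_f$. These radii tend to infinity uniformly as $g\to\infty$.

The truncated quadrilaterals depend smoothly on $(u,u',\rho)$, including at $\rho=0$. Each of them can thus be mapped to the truncated ideal square by a $(1+o(1))$-bi-Lipschitz homeomorphism that has constant speed on each side. These maps fit together into a homeomorphism from the complement of the disks in $X$ to the complement of the cusp neighborhoods in $Y$.

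Let $\gamma$ be a closed geodesic in $X$. We transport it to $Y$, using this homeomorphism outside the disks. Consider a chord of $\gamma$ of length $d$ in a disk of radius $T$. It subtends a boundary arc of length $s\leq\pi\sinh T$, and
\[
\sinh(d/2)=\sinh T\,\sin\bigl(s/(2\sinh T)\bigr).
\]
We replace the chord by the geodesic segment in $Y$ homotopic to the image of that arc. Its length $d'$ satisfies $\sinh(d'/2)=(1+o(1))s/2$. If $s\leq\sqrt{\sinh T}$, then $\sinh(d'/2)\leq(1+o(1))\sinh(d/2)$, and so $d'\leq(1+o(1))d$ by concavity of $\arcsinh$. Otherwise $d$ tends to infinity and $\sinh(d'/2)\leq2\sinh(d/2)$, which gives the same conclusion.

We obtain a closed curve $\gamma'$ in $Y$ which is at most $1+o(1)$ times as long as $\gamma$, and which becomes homotopic to $\gamma$ when the punctures are filled in. In particular, $\gamma'$ is neither trivial nor peripheral. If $\gamma$ is not one of the $n$ curves, then $\gamma'$ is not homotopic to one. By Lemma~\ref{lem:cusped}, the length of $\gamma$ is then at least $(1-o(1))\bigl((1+\eps/2)p\lambda-O(1)\bigr)$. This exceeds $p\lambda+1$ for $p\geq p_0(\eps)$ and $g$ large, whereas the $n$ curves have the same length $p\lambda+o(1)$.
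\end{proof}

\section{Critical point and index}\label{sec:critical}

A surface is \emph{eutactic} if no tangent vector has nonnegative derivative on the lengths of all its systoles and positive derivative on one of them. Akrout \cite[Theorem 1]{Akrout} proved that the critical points of $\sys$ of index $j$ are the eutactic surfaces whose set of systoles has rank $j$.

We need a description of the linear relations between length differentials. Take finitely many simple closed geodesics $\alpha$ on a closed surface $\Gamma\backslash\HH$, with real coefficients $c_\alpha$. A \emph{potential} is a locally constant map $v$ from the complement of their lifts to $\R^{2,1}$ which jumps by $c_\alpha\nu$ across each lift of $\alpha$. Here $\nu$ is the unit normal vector of the lift that points to the side being entered. The following fact is standard; compare \cite{Goldman,Mess}.

\begin{lem}\label{lem:potential}
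We have $\sum c_\alpha\,d\ell_\alpha=0$ if and only if there is a $\Gamma$-equivariant potential.
\end{lem}
\begin{proof}
We get a potential by summing the jumps over the lifts that separate a point from a base point, and any two potentials differ by a constant. The vector $v(\gamma y)-\gamma v(y)$ is independent of $y$ and defines a cocycle $\Gamma\to\R^{2,1}$. This cocycle is a coboundary if and only if some potential is equivariant.

Identify $\R^{2,1}$ with the Lie algebra of $\mathrm{PSL}_2(\R)$, so that $H^1(\Gamma,\R^{2,1})$ is the tangent space to $\T_g$. Then $\nu$ is the infinitesimal translation along $\nu^\perp$. Up to a universal nonzero factor, the cocycle thus represents $\sum c_\alpha t_\alpha$, where $t_\alpha$ is the Fenchel--Nielsen twist vector. By Wolpert's duality \cite{Wolpert}, the Weil--Petersson form sends $t_\alpha$ to a fixed nonzero multiple of $d\ell_\alpha$.
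\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
Part (i) follows from \eqref{eq:N} and Propositions~\ref{prop:metric} and~\ref{prop:systoles}.

Each component of the complement of the lifted systoles in $\HH$ contains exactly one vertex $y$ of the tiling by quadrilaterals. If $y$ corresponds to the face $f$, let $v=r_fy$ on this component. The map $v$ is equivariant. On each quadrilateral its values are the four vectors $v_{ij}$, so it jumps by $A=e^{u_\alpha}\nu$ across $\alpha$. By Lemma~\ref{lem:potential},
\[
\sum_\alpha e^{u_\alpha}\,d\ell_\alpha=0\quad\text{at }X.
\]
The coefficients are positive, so $X$ is eutactic, and its systoles have rank at most $n-1$.

On the other hand, $\eta\mapsto X_\eta$ is a smooth local section of the map $\Pi(\ell_\alpha)_\alpha:\T_g\to V$. This map is therefore a submersion at $X$, and the rank is exactly $n-1$. This proves (ii). Near $X$, the zero set of the same map is a submanifold of codimension $n-1$. The systoles of a surface close to $X$ are among those of $X$, so on this submanifold they are exactly the $n$ curves. This proves (iii).
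\end{proof}

\section{Lower bounds}\label{sec:lower}

Now let $X\in\T_g$ be any surface with $\sys(X)=\ell\geq500$ and a filling set $\calS$ of systoles of rank $r$. Choose a subset $\calB\subset\calS$ of $r$ curves whose length differentials span those of $\calS$. We will show that $\calB$ nearly fills, and that this forces it to be long.

\subsection*{The complement of a basis}
By a \emph{subsurface} we mean a union $U$ of components of the complement of finitely many disjoint simple closed geodesics. Its metric completion $\overline U$ is a compact surface with geodesic boundary, and $\per(U)$ denotes the length of that boundary. Let $\delta=4\pi/(\ell-4)$.

\begin{lem}\label{lem:thin}
If $U$ is a nonempty subsurface disjoint from the curves in $\calB$, then $\overline U$ contains a geodesic arc of length at most $2\delta$ that is orthogonal to the boundary at both ends.
\end{lem}
\begin{proof}
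Suppose not, so that the boundary of $\overline U$ has an embedded collar of width $\delta$. Since $\calS$ fills, some $\beta\in\calS$ meets $U$, and $\beta\notin\calB$. Distinct lifts of $\beta$ are at distance at least $\ell/2$. Indeed, an arc between them can be closed up into an essential loop by at most half of $\beta$.

We claim that each component $P$ of $U\setminus\beta$ has $\chi(P)<0$. This is clear if its completion has no corners. Otherwise it has $2k$ corners, which are the ends of $k\geq1$ sides lying in the boundary of $\overline U$. Each such side lifts to a segment between two distinct lifts of $\beta$. It has a subsegment of length at least $\ell/2-2$ along which the distance to the first of these lifts stays between $1$ and $\ell/2-1$. This subsegment is at distance at least $1>\delta$ from all lifts of $\beta$, so the part of the collar over it lies in $P$. The area of $P$ is therefore at least $k(\ell/2-2)\delta=2\pi k$. By the Gauss--Bonnet formula, it is less than $2\pi k-2\pi\chi(P)$. The claim follows.

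There is a linear relation among the differentials of $\calB\cup\{\beta\}$ with $c_\beta=1$. Let $v$ be an equivariant potential for it, as in Lemma~\ref{lem:potential}. On a lift of $P$, the map $v$ is constant, and its value is fixed by a non-elementary subgroup of $\Gamma$. This value must be $0$. Hence $v$ vanishes on both sides of $\beta$ inside $U$, although it jumps by a unit vector there. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:prune}
Every subsurface $U$ disjoint from the curves in $\calB$ satisfies $\per(U)\geq|\chi(U)|\log\ell$.
\end{lem}
\begin{proof}
We use induction on $|\chi(U)|$, starting with the empty subsurface. Let $d\leq2\delta$ be the length of an arc given by Lemma~\ref{lem:thin}. In the double of $\overline U$, it yields a primitive closed geodesic of length $2d<2\arcsinh1$. By the collar theorem \cite[Chapter 4]{Buser}, this geodesic is simple and has an embedded collar of half-width $T=\arcsinh(1/\sinh d)\geq\log(1/d)$.

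The collar meets $\overline U$ in a rectangle. Two of its sides have length $2T$ and lie in the boundary, and the other two have length $d\coth d\leq2$. Removing the rectangle raises the Euler characteristic by $1$ and creates no disk. It lowers the perimeter by at least
\[
4T-4\geq4\log\frac{\ell-4}{8\pi}-4\geq\log\ell.
\]
Discard any annuli and straighten the boundary of what is left. This gives a subsurface $U'\subset U$ with $|\chi(U')|=|\chi(U)|-1$ and $\per(U')\leq\per(U)-\log\ell$.
\end{proof}

\subsection*{Length of a basis}
The idea of assembling a graph from essential arcs, so that its angles average $\pi/2$, is taken from \cite{GWW}. We stop before any disk appears, which lets us use an elementary area estimate.

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
We construct a graph $G$ in the union of the curves in $\calB$, starting with one of them. At every stage, each component $P$ of $X\setminus G$ will have interior angles at most $\pi$ and will not be a disk. It then lifts to a convex subset of $\HH$. If $\chi(P)<0$, the interior of its convex core is a subsurface isotopic to $P$, of no larger perimeter. Let $U$ be the union of these subsurfaces.

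As long as some $\alpha\in\calB$ meets $U$, we add to $G$ the closure of a component of $\alpha\setminus G$ that meets $U$. This is either a closed geodesic disjoint from $G$ or an arc with ends on $G$. A boundary-parallel geodesic arc in $P$ does not enter the interior of the core, so the arc is essential and no disk is created. The process stops after finitely many steps, and $U$ is then disjoint from the curves in $\calB$.

Let $a$ be the number of arcs that were added, and let $\Lambda\leq r\ell$ be the length of $G$. Each arc raises $\chi(X\setminus G)$ by $1$, so $|\chi(U)|=2g-2-a$. Since $\per(U)\leq2\Lambda$, Lemma~\ref{lem:prune} gives
\begin{equation}\label{eq:core}
2g-2-a\leq2\Lambda/\log\ell.
\end{equation}

Each end of an arc subdivides an angle. This creates at most two corners in the complement and adds $\pi$ to the sum of the exterior angles. In the end there are $k\leq4a$ corners, and their exterior angles add up to $2\pi a$.

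Lift a boundary component with corners to a periodic polygonal line in $\HH$, and join its corners to a fixed point at infinity of its holonomy. By convexity, these rays split the interior angles. The sum of the exterior angles over one period therefore equals the total area of the triangles formed over the sides in one period. A triangle with an ideal vertex opposite a side of length $s$ has area $\int_I\sech x\,dx$ for some interval $I$ of length $s$. (Put the ideal vertex at $\infty$ and the side on the unit circle.) Its area is thus at most
\[
\int_{-s/2}^{s/2}\sech x\,dx\leq\frac\pi2+\frac{s-\lambda}{\sqrt2},
\]
since the left side is concave in $s$ and the right side is its tangent at $s=\lambda$. Summing over the $k$ sides and using $\pi/2>\lambda/\sqrt2$, we get
\[
2\pi a\leq4a\Bigl(\frac\pi2-\frac\lambda{\sqrt2}\Bigr)+\frac{2\Lambda}{\sqrt2},
\]
that is, $a\leq\Lambda/(2\lambda)$. Together with \eqref{eq:core}, this gives $\kappa(g-1)\leq\Lambda\,(1+\kappa/\log\ell)$.
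\end{proof}

Surfaces with bounded systole are easier to handle.

\begin{lem}\label{lem:bounded}
For every $\ell_0$ there is a $c>0$ such that any filling set of systoles of length $\ell\leq\ell_0$ on a surface of genus $g$ has rank at least $c(g-1)$.
\end{lem}
\begin{proof}
The perimeter of a hyperbolic disk exceeds its area, so the set has at least $2\pi(g-1)/\ell_0$ elements, as observed in \cite{APP}. Two of them cross, so $\ell\geq2\arcsinh1$ by the collar theorem. Every systole that meets a given systole $\alpha$ is homotopic to a loop of length at most $2\ell$ based at a fixed point of $\alpha$. The lifts of this point are $\ell$-separated in $\HH$, so the number of such systoles is bounded in terms of $\ell_0$. We can therefore select $c(g-1)$ pairwise disjoint systoles. Their lengths are part of a system of Fenchel--Nielsen coordinates, and hence have independent differentials.
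\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the upper bounds, apply Theorem~\ref{thm:construction} with $p=\lfloor(1-\eps)\log g/\lambda\rfloor$ and let $\eps\to0$.

Let $r(g)$ be the least rank of a filling set of systoles in genus $g$. Apply Lemma~\ref{lem:bounded} when $\ell\leq\ell_0$, and Theorem~\ref{thm:rank} with the area bound $\ell\leq2\log(4g-2)$ when $\ell>\ell_0$. Letting $\ell_0\to\infty$ gives $r(g)\geq(\kappa/2-o(1))g/\log g$. Clearly $\fil(g)\geq r(g)$.

If the systoles of a surface do not fill, then some tangent vector has positive derivative on all of their lengths \cite{Thurston}; see also \cite{Schmutz}. So the systoles of a critical point fill, and $\ind(g)\geq r(g)$ by Akrout's theorem.

Finally, $\X_g$ is semianalytic, so its dimension is that of some smooth submanifold contained in it. Choose a point of this submanifold with as few systoles as possible. Near that point, the set of systoles is constant along the submanifold. Its tangent space is thus annihilated by the differences $d\ell_\alpha-d\ell_\beta$ of their differentials, which span a space of dimension at least $r(g)-1$. Hence $\codim\X_g\geq r(g)-1$.
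\end{proof}

\subsection*{Questions}
Let $s(g)$ be the maximum of $\sys$ on $\T_g$. The proof above shows that all three quantities in Theorem~\ref{thm:main} are at least $(\kappa-o(1))g/s(g)$. Theorem~\ref{thm:construction} would match this bound if $s(g)$ could be used in place of $\log g$.

\begin{question}
Are $\fil(g)$, $\codim\X_g$ and $\ind(g)$ all asymptotic to $\kappa g/s(g)$?
\end{question}

Congruence covers of arithmetic surfaces have systole about $\frac43\log g$ \cite{BS}, which suggests a first test.

\begin{question}
Is $\fil(g)\leq(\frac34\kappa+o(1))g/\log g$ along some sequence of genera?
\end{question}

\begin{thebibliography}{99}

\bibitem{Akrout} H. Akrout, \emph{Singularit\'es topologiques des systoles g\'en\'eralis\'ees}, Topology \textbf{42} (2003), 291--308.

\bibitem{APP} J. W. Anderson, H. Parlier and A. Pettet, \emph{Small filling sets of curves on a surface}, Topology Appl. \textbf{158} (2011), 84--92.

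\bibitem{Brooks} R. Brooks, \emph{Platonic surfaces}, Comment. Math. Helv. \textbf{74} (1999), 156--170.

\bibitem{Buser} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem{BS} P. Buser and P. Sarnak, \emph{On the period matrix of a Riemann surface of large genus}, Invent. Math. \textbf{117} (1994), 27--56.

\bibitem{Cai} Y. Cai, \emph{A note on surfaces with large systoles}, arXiv:2608.26660.

\bibitem{Chen} C. Chen, \emph{Index gap of the systole function}, arXiv:2309.05801.

\bibitem{ES} P. Erd\H os and H. Sachs, \emph{Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl}, Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe \textbf{12} (1963), 251--257.

\bibitem{Fillastre} F. Fillastre, \emph{Fuchsian polyhedra in Lorentzian space-forms}, Math. Ann. \textbf{350} (2011), 417--453.

\bibitem{FB} M. Fortier Bourque, \emph{Hyperbolic surfaces with sublinearly many systoles that fill}, Comment. Math. Helv. \textbf{95} (2020); arXiv:1904.01945.

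\bibitem{FBdim} M. Fortier Bourque, \emph{The dimension of Thurston's spine}, Int. Math. Res. Not. (2024), no.~4, 3487--3496.

\bibitem{GWW} Y. Gao, J. Wang and Z. Wang, \emph{Shortest filling geodesics on hyperbolic surfaces}, arXiv:2506.12465.

\bibitem{Goldman} W. M. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. \textbf{85} (1986), 263--302.

\bibitem{IM} I. Irmer and O. Mathieu, \emph{Small systole sets and Coxeter groups}, arXiv:2310.15531.

\bibitem{MathieuDim} O. Mathieu, \emph{Estimating the dimension of Thurston spine}, arXiv:2310.15618.

\bibitem{Mathieu} O. Mathieu, \emph{Filling surfaces with very few systoles}, arXiv:2606.28954.

\bibitem{MWW} B. D. McKay, N. C. Wormald and B. Wysocka, \emph{Short cycles in random regular graphs}, Electron. J. Combin. \textbf{11} (2004), R66.

\bibitem{Mess} G. Mess, \emph{Lorentz spacetimes of constant curvature}, Geom. Dedicata \textbf{126} (2007), 3--45.

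\bibitem{Penner} R. C. Penner, \emph{The decorated Teichm\"uller space of punctured surfaces}, Comm. Math. Phys. \textbf{113} (1987), 299--339.

\bibitem{PW} B. Petri and A. Walker, \emph{Graphs of large girth and surfaces of large systole}, Math. Res. Lett. \textbf{25} (2018), 1937--1956.

\bibitem{Schmutz} P. Schmutz Schaller, \emph{Systoles and topological Morse functions for Riemann surfaces}, J. Differential Geom. \textbf{52} (1999), 407--452.

\bibitem{Thurston} W. P. Thurston, \emph{A spine for Teichm\"uller space}, preprint, 1985.

\bibitem{Wolpert} S. Wolpert, \emph{The Fenchel--Nielsen deformation}, Ann. of Math. (2) \textbf{115} (1982), 501--528.

\end{thebibliography}

\end{document}
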